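\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amscd}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rmK}{\mathrm{K}}
\newcommand{\KO}{\mathrm{KO}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}

\title[A Dirac obstruction invisible to the $C^*$-index]{A Dirac obstruction to positive scalar curvature which is invisible to the maximal $C^*$-index}
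\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chang, Weinberger and Yu attached to a compact spin manifold with boundary an index in the K-theory of a maximal relative group $C^*$-algebra. The maximal strong relative Novikov conjecture asserts that the corresponding assembly map is injective. We show that this is false, even rationally, for a homomorphism from a torsion-free hyperbolic group onto $\bZ^3$.

In every dimension $n\ge5$ we then find a compact domain in the $n$-torus whose maximal relative index vanishes, although the Dirac operator prevents complete metrics of uniformly positive scalar curvature on its interior. The obstruction comes from the $\ell^1$-algebra and survives Bott stabilization. Hence the analogues for manifolds with boundary of Schick's conjecture and of the stable Gromov--Lawson--Rosenberg conjecture both fail.
\end{abstract}

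\maketitle

\section{Introduction}

Consider a closed connected spin manifold $M$ and its Rosenberg index $\alpha(M)$ in the K-theory of $C^*_{\max}\pi_1(M)$. Schick conjectured in \cite[Conjecture 1.5]{SchickICM} that this class accounts for every obstruction to positive scalar curvature which comes from the index theory of Dirac operators. A serious test for the conjecture was the codimension $2$ obstruction of Gromov--Lawson and Hanke--Pape--Schick \cite{HPS}. It was settled by Kubota \cite{Kubota}; see also Kubota and Schick \cite{KubotaSchick}.

\begin{theorem}\label{theo:known}
Let $N\subset M$ be a closed connected submanifold of codimension $2$ with trivial normal bundle, such that the inclusion is injective on $\pi_1$ and surjective on $\pi_2$. Then some homomorphism
\[
\rho_{M,N}\colon \rmK_*(C^*_{\max}\pi_1(M))\to \rmK_{*-2}(C^*_{\max}\pi_1(N))
\]
sends $\alpha(M)$ to $\alpha(N)$.
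\end{theorem}

Kubota's argument passes through a manifold with boundary. For a homomorphism $\varphi\colon\Lambda\to\Gamma$, Chang, Weinberger and Yu \cite{CWY} introduced an algebra $C^*_{\max}(\Gamma,\Lambda)$, which up to suspension is the mapping cone of $C^*_{\max}\Lambda\to C^*_{\max}\Gamma$, and an assembly map
\[
\mu\colon \KO_*(B\Gamma,B\Lambda)\to \KO_*(C^*_{\max}(\Gamma,\Lambda)).
\]
Let $W$ be a compact connected spin manifold with connected boundary, and take for $\varphi$ the map $\pi_1(\partial W)\to\pi_1(W)$. The image of the fundamental class under $\mu$ is the \emph{relative index} $\alpha(W,\partial W)$. It vanishes if $W$ has a metric of positive scalar curvature which is a product near the boundary \cite{CWY,SchickSeyedhosseini}.

For torsion-free groups, the \emph{maximal strong relative Novikov conjecture} says that $\mu$, or its complex version, is injective; compare \cite{CWY,DTWY}. Injectivity theorems are due to Kubota \cite{Kubota} and to Deng, Tian, Wang and Yu \cite{DTWY}. They assume that the kernel of $\varphi$ is well behaved, for example a-T-menable. Our first result shows that some assumption of this kind is unavoidable.

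\begin{theorem}\label{theo:novikov}
For every finitely presented group $\Gamma$ there are a torsion-free hyperbolic group $\Lambda$ and an epimorphism $\varphi\colon\Lambda\to\Gamma$ such that the kernel of
\[
\mu\otimes\bQ\colon \rmK_*(B\Gamma,B\Lambda)\otimes\bQ\to \rmK_*(C^*_{\max}(\Gamma,\Lambda))\otimes\bQ
\]
contains a copy of $\bigoplus_{k\ge3}H_k(\Gamma;\bQ)$. The same is true in real K-theory. In particular, the maximal strong relative Novikov conjecture fails rationally for $\Gamma=\bZ^3$.
\end{theorem}

For $\Gamma=\bZ^3$, both groups are torsion-free, have finite classifying spaces and satisfy the Baum--Connes conjecture. One might suspect that the classes in the kernel are irrelevant to scalar curvature. Our main result is that they do obstruct it, and that the Dirac operator proves this.

We write $u\colon M\to B\pi_1(M)$ for the classifying map. A \emph{higher $\hat A$-genus of degree $k$} is a number $\langle \hat A(M)\cup u^*c,[M]\rangle$ with $c\in H^k(\pi_1(M);\bQ)$.

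\begin{theorem}\label{theo:main}
Let $M$ be a closed connected spin manifold of dimension $n\ge5$ with fundamental group $\Gamma$. There is a finite $2$-complex in $M$ such that the complement $W$ of its open regular neighborhood has the following properties.
\begin{enumerate}
\item We have $\pi_1(W)=\Gamma$ and
\[
\alpha(W,\partial W)=0\in\KO_n\bigl(C^*_{\max}(\pi_1(W),\pi_1(\partial W))\bigr).
\]
The boundary and the double of $W$ admit positive scalar curvature.
\item Assume that $\rmK_*(B\Gamma)\to\rmK_*(C^*_r\Gamma)$ is rationally injective and that $M$ has a non-zero higher $\hat A$-genus of degree at least $3$. Then the interior of $W$ has no complete metric of uniformly positive scalar curvature. Neither has its product with any closed simply connected spin manifold $L$ with $\hat A(L)\neq0$.
\end{enumerate}
We can arrange that the interior of $W$ contains a prescribed closed submanifold $N\subset M$ of codimension at least $3$.
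\end{theorem}

The assumptions in (2) hold if $M$ has non-positive sectional curvature, for example if $M=T^n$. Attaching a cylinder, we see that $W\times L$ then has no metric of positive scalar curvature which is a product near the boundary. For $L$ a power of the Bott manifold, this disproves the analogue for pairs of the stable Gromov--Lawson--Rosenberg conjecture. Part (2) is proved by index theory of the Dirac operator, so the analogue for pairs of Schick's conjecture fails as well. No other $C^*$-completion does better, since the maximal one maps to all of them.

The theorem also marks a boundary for the phenomenon in Theorem \ref{theo:known}. In the torus example we can take $W$ to contain $N=T^{n-3}$. By contrast, a domain which contains $T^{n-2}$ always has non-zero relative index, see Proposition \ref{prop:codim2}.

We do not decide Schick's conjecture for closed manifolds, nor the maximal strong Novikov conjecture for a single group. Our construction needs $\varphi$ to have a large kernel. Failure of injectivity has recently been established for the reduced assembly map of a group \cite{OpenAIgroup} and for the reduced and maximal coarse assembly maps \cite{OpenAIcoarse}. For the vanishing of higher $\hat A$-genera on closed manifolds with arbitrary fundamental group, see \cite{higherA}.

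The proof has two parts. First, we use the Rips construction of Ollivier and Wise \cite{OllivierWise} to write $\Gamma$ as the quotient of a $2$-dimensional group $\Lambda$ by a subgroup with property (T). The Kazhdan projection of this subgroup makes all of $\rmK_*(C^*_{\max}\Gamma)$ come from $\Lambda$. The idea of using Kazhdan projections against injectivity goes back to the groupoid examples of Higson, Lafforgue and Skandalis \cite{HLS}.

Second, $C^*$-index theory retains from the Lichnerowicz formula only a spectral gap. The formula is pointwise, however, and by the domination principle of Hess, Schrader and Uhlenbrock \cite{HSU} it also makes the Green kernel integrable. We deduce that the index of a complete manifold with uniformly positive scalar curvature at infinity comes from $\ell^1\Lambda$. There Lafforgue's theorem \cite{Lafforgue} applies. Indices in $\ell^1$-algebras were studied before by Wang, Xie and Yu \cite{WXY}, under a quantitative geometric condition. We need no such condition, and no bounded geometry.

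\section{Proof of the theorems}

We abbreviate $C^*_{\max}G$ to $C^*G$, and use real $C^*$-algebras whenever $\KO$ appears. The map induced by $\varphi\colon\Lambda\to\Gamma$ on any of the algebras or spaces below is also called $\varphi$. The image of $\alpha(M)$ in the complex K-theory of the reduced algebra is denoted by $\alpha_r(M)$.

The groups are supplied by the following theorem.

\begin{proposition}[Ollivier--Wise]\label{prop:OW}
For every finitely presented group $\Gamma$ there is an exact sequence
\[
1\to K\to\Lambda\xrightarrow{\varphi}\Gamma\to1
\]
in which $K$ has property {\rm(T)} and $\Lambda$ is a torsion-free hyperbolic group of cohomological dimension at most $2$.
\end{proposition}

Indeed, \cite[Theorem 1.1]{OllivierWise} gives such a sequence in which $\Lambda$ has a finite graphical $\frac16$-presentation. Groups with such a presentation have the listed properties by \cite[Theorem 1]{Ollivier}.

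We will also use the following standard facts.
\begin{enumerate}
\item The assembly maps form a commutative diagram with exact rows
\[
\begin{CD}
\KO_n(B\Lambda) @>{\varphi_*}>> \KO_n(B\Gamma) @>{j}>> \KO_n(B\Gamma,B\Lambda)\\
@VV{\mu}V @VV{\mu}V @VV{\mu}V\\
\KO_n(C^*\Lambda) @>{\varphi_*}>> \KO_n(C^*\Gamma) @>{j}>> \KO_n(C^*(\Gamma,\Lambda)),
\end{CD}
\]
natural for commutative squares of groups, and likewise in complex K-theory \cite{CWY,Kubota}.

\item Let a closed spin manifold $M=W\cup X$ be cut along a connected hypersurface, and put $\Gamma=\pi_1(M)$, $\Lambda=\pi_1(X)$. Under excision, $[W,\partial W]$ corresponds to the image of $[M]$ in $\KO_n(M,X)$. By (1), the map induced by $(W,\partial W)\subset(M,X)$ therefore sends
\[
\alpha(W,\partial W)\longmapsto j(\alpha(M))\in\KO_n(C^*(\Gamma,\Lambda)).
\]

\item Let $Z$ be a complete spin manifold of even dimension with a map to $B\Gamma$. The Dirac operator twisted with the flat $C^*_r\Gamma$-bundle is regular and self-adjoint \cite{HPS}. If the scalar curvature is uniformly positive outside a compact set, this operator is Fredholm and has an index $\ind_\Gamma(Z)\in\rmK_0(C^*_r\Gamma)$. For closed $Z$ the index is bordism invariant. Moreover, let $Z_0\cup Z_1$ and $Z_0'\cup Z_1'$ be two such manifolds, cut along compact hypersurfaces near which all data are identified. Then the relative index theorem \cite{Bunke} gives
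\[
\ind_\Gamma(Z_0\cup Z_1)+\ind_\Gamma(Z_0'\cup Z_1')=\ind_\Gamma(Z_0\cup Z_1')+\ind_\Gamma(Z_0'\cup Z_1).
\]

\item The complex assembly map factors as
\[
\rmK_*(B\Lambda)\to\rmK_*(\ell^1\Lambda)\to\rmK_*(C^*\Lambda).
\]
If $\Lambda$ is torsion-free and hyperbolic, the first arrow is an isomorphism. This is Lafforgue's theorem on unconditional completions \cite{Lafforgue}, which applies to hyperbolic groups by Mineyev and Yu \cite{MineyevYu}.
\end{enumerate}

The second arrow in (4) can be very far from surjective. The reason is the following familiar property of Kazhdan projections.

\begin{lemma}\label{lem:split}
If $\varphi\colon\Lambda\to\Gamma$ is surjective and its kernel $K$ has property {\rm(T)}, then $\varphi\colon C^*\Lambda\to C^*\Gamma$ has a $*$-homomorphic section, over $\bR$ and over $\bC$. In particular, the lower map $j$ in {\rm(1)} is zero.
\end{lemma}

\begin{proof}
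Choose a finite generating set $S$ of $K$ and put $\Delta_K=\sum_{s\in S}(1-s)^*(1-s)$. By property (T), zero is isolated in the spectrum of $\Delta_K$ in $C^*\Lambda$. The corresponding spectral projection $p$ is a limit of real polynomials in $\Delta_K$. In each unitary representation of $\Lambda$ it projects onto the $K$-fixed vectors. These form a subrepresentation because $K$ is normal, so $p$ is central. Hence $g\mapsto pg$ is a unitary representation in $pC^*\Lambda$ which is trivial on $K$. It induces a homomorphism $C^*\Gamma\to pC^*\Lambda$, which is a section since $\varphi(p)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:novikov}]
Take $\varphi$ from Proposition \ref{prop:OW}. By (1) and Lemma \ref{lem:split}, we have $\mu\circ j=j\circ\mu=0$. On the other hand, $H_k(\Lambda;\bQ)=0$ for $k\ge3$. So $H_k(B\Gamma;\bQ)\to H_k(B\Gamma,B\Lambda;\bQ)$ is injective in these degrees. The Chern character, or the Pontryagin character in the real case, gives the claim.
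\end{proof}

Next we realize $\varphi$ inside a given manifold.

\begin{lemma}\label{lem:domain}
Let $M$ and $N$ be as in Theorem \ref{theo:main}, and let $\varphi\colon\Lambda\to\Gamma$ be as in Proposition \ref{prop:OW}. There is a finite connected $2$-complex in $M$ with a smooth regular neighborhood $X\subset M\setminus N$ such that $\pi_1(X)\to\pi_1(M)$ is identified with $\varphi$. The closure $W$ of $M\setminus X$ satisfies part {\rm(1)} of Theorem \ref{theo:main}.
\end{lemma}

\begin{proof}
Let $P$ be a finite simplicial $2$-complex with fundamental group $\Lambda$, and choose a map $P\to M$ inducing $\varphi$. Since $2+2<n$ and $2+\dim N<n$, general position makes it an embedding which misses $N$. Let $X$ be a thin regular neighborhood of $P$.

The spaces $\partial X$ and $W$ are deformation retracts of $X\setminus P$ and $M\setminus P$. As $P$ has codimension at least $3$, both are connected, and $\partial X\subset X$ and $W\subset M$ induce isomorphisms on $\pi_1$. The map in (2) is therefore an isomorphism. It sends $\alpha(W,\partial W)$ to $j(\alpha(M))$, which is zero by Lemma \ref{lem:split}.

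The manifold $X$ is built from a disc by attaching handles of index $1$ and $2$. So $\partial W$ arises from $S^{n-1}$ by surgeries of codimension at least $n-2\ge3$, and has positive scalar curvature by the surgery theorem. The double of $W$ has fundamental group $\Gamma$, because $\varphi$ is onto, and it is spin null-bordant over $B\Gamma$. It has positive scalar curvature by the bordism theorem. For both theorems see \cite{RosenbergStolz}.
\end{proof}

In the situation of Lemma \ref{lem:domain}, the class $\alpha(M)$ comes from $C^*\pi_1(X)$. We will show that positive scalar curvature on the complement of $X$ would force it to come from $\ell^1\pi_1(X)$. The analytic statement behind this holds for arbitrary groups.

\begin{theorem}\label{theo:l1}
Let $Z$ be a complete connected spin manifold of even dimension whose scalar curvature is uniformly positive outside a compact set. Let $\Lambda=\pi_1(Z)$ and let $\varphi\colon\Lambda\to\Gamma$ be an epimorphism. Then $\ind_\Gamma(Z)$ lies in the image of
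\[
\varphi_*\colon\rmK_0(\ell^1\Lambda)\to\rmK_0(C^*_r\Gamma).
\]
\end{theorem}

We first explain how it implies our main result.

\begin{corollary}\label{cor:localize}
Let $M=W\cup X$ be a closed connected spin $n$-manifold, cut along a connected hypersurface. Assume that $\varphi\colon\Lambda=\pi_1(X)\to\pi_1(M)=\Gamma$ is onto and that the interior of $W$ has a complete metric of uniformly positive scalar curvature. Then $\alpha_r(M)$ lies in the image of $\varphi_*\colon\rmK_n(\ell^1\Lambda)\to\rmK_n(C^*_r\Gamma)$.
\end{corollary}

\begin{proof}
Suppose first that $n$ is even. A parallel copy of $\partial W$ cuts the interior of $W$ into a compact part $W_0\cong W$ and an end $E\cong\partial W\times[0,\infty)$. Let $X^-$ be $X$ with the opposite spin structure. Map the double $X^-\cup X$ to $B\Gamma$ by folding it onto $X$. Give it a metric which, near the cutting hypersurface, agrees with that of $W_0\cup E$. By (3),
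\[
\ind_\Gamma(W_0\cup E)+\ind_\Gamma(X^-\cup X)=\ind_\Gamma(W_0\cup X)+\ind_\Gamma(X^-\cup E).
\]
On the left, the first term vanishes by the Lichnerowicz formula and the second by bordism invariance. Thus $\alpha_r(M)=-\ind_\Gamma(Z)$ for $Z=X^-\cup E$. This manifold has fundamental group $\Lambda$ and its map to $B\Gamma$ induces $\varphi$. So Theorem \ref{theo:l1} applies.

If $n$ is odd, apply the even case to $M\times S^1$. By Fourier transform, the relevant map factors as
\[
\ell^1(\Lambda\times\bZ)\to C(S^1;\ell^1\Lambda)\to C(S^1;C^*_r\Gamma)=C^*_r(\Gamma\times\bZ).
\]
For complex Banach algebras $B$ there is a natural projection $\rmK_0(C(S^1;B))\to\rmK_1(B)$. For $B=C^*_r\Gamma$ it sends $\alpha_r(M\times S^1)$ to $\alpha_r(M)$ by the product formula, compare \cite[Proposition 2.1]{KubotaSchick}. Naturality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
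Take $W$ and $X$ from Lemma \ref{lem:domain}. Only part (2) is left. Suppose that the interior of $W$ has a complete metric of uniformly positive scalar curvature, and write $\mu_r$ for the reduced assembly map of $\Gamma$. By Corollary \ref{cor:localize}, fact (4) and naturality of assembly, there is $\xi\in\rmK_n(B\Lambda)$ with
\[
\mu_r(u_*[M])=\alpha_r(M)=\mu_r(\varphi_*\xi).
\]
As $\mu_r$ is rationally injective, $u_*[M]-\varphi_*\xi$ is a torsion class. For $c\in H^k(\Gamma;\bQ)$ with $k\ge3$ we get
\[
\langle\hat A(M)\cup u^*c,[M]\rangle=\langle c,\ch(u_*[M])\rangle=\langle\varphi^*c,\ch(\xi)\rangle=0,
\]
because $H^k(\Lambda;\bQ)=0$. This contradicts the assumption.

The decomposition $M\times L=(W\times L)\cup(X\times L)$ has the same fundamental groups, and the higher $\hat A$-genera are multiplied by $\hat A(L)$. So the same argument applies to it.
\end{proof}

We now turn to Theorem \ref{theo:l1}. Since we know nothing about the geometry of $Z$ at infinity, we first represent the index by a projection which is standard outside a compact set. The construction is a variant of the graph projection \cite{ENN}, with a compactly supported mass.

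Let $S=S^+\oplus S^-$ be the complex spinor bundle, with projections $\pi_\pm$ and grading $\epsilon=\pi_+-\pi_-$. Choose $\kappa>0$ and a non-empty compact set $C\subset Z$ such that $\scal/4\ge2\kappa$ outside $C$. Choose $b>0$ with $b^2+\scal/4\ge\kappa$ on $C$. By completeness there is a smooth, compactly supported function $m\ge0$ which equals $b$ near $C$ and satisfies $|dm|\le\kappa$. Put $a=\sqrt m$ and
\[
H=D+m\epsilon .
\]
Here $D$ is the Dirac operator of a covering of $Z$, or the Dirac operator on the Hilbert $C^*_r\Gamma$-module $\cE$ of twisted $L^2$-spinors. As $D$ anticommutes with $\epsilon$, the Lichnerowicz formula gives
\begin{equation}\label{eq:lich}
H^2=\nabla^*\nabla+V,\qquad V=\tfrac14\scal+m^2+c(dm)\epsilon\ \ge\ \kappa,
\end{equation}
where $c$ is Clifford multiplication. The inequality holds at every point. In particular $H$ is self-adjoint and invertible.

\begin{lemma}\label{lem:projection}
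In each of these settings, $f=\pi_-+aH^{-1}a$ is a projection. On $\cE$ the difference $f-\pi_-$ is compact, and
\[
\ind_\Gamma(Z)=[f]-[\pi_-]\in\rmK_0(C^*_r\Gamma).
\]
\end{lemma}

\begin{proof}
From $D\pi_+=\pi_-D$ we get $H\pi_+-\pi_-H=m$. Multiplying by $H^{-1}$ on both sides and using $\pi_+=1-\pi_-$ yields
\[
H^{-1}=\pi_-H^{-1}+H^{-1}\pi_-+H^{-1}mH^{-1}.
\]
It follows that $\pi_-+vH^{-1}w$ is idempotent whenever $v,w$ are bounded continuous functions on $Z$ with $vw=m$. The case $v=w=a$ is the first claim.

Now work on $\cE$. For $0\le t<1$ put $w_t=1-t+ta$ and $v_t=m/w_t$, and put $v_1=w_1=a$. Both families are continuous in the supremum norm, since $|v_t-a|\le(1-t)|a-1|/t$ for $0<t<1$. Each $v_t$ has compact support, so $v_tH^{-1}$ is compact by the Rellich lemma. We obtain a path of idempotents, all compact perturbations of $\pi_-$, which joins $f$ to
\[
e=\pi_-+mH^{-1}=H\pi_+H^{-1}.
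\]
The class $[e]-[\pi_-]$ is the index of $\pi_-\colon\im e\to\im\pi_-$. The operator $H$ maps the domain of $D^+$, with its graph norm, isomorphically onto $\im e$. The composition of these two maps is $\pi_-H\pi_+=D^+$, whose index is $\ind_\Gamma(Z)$.
\end{proof}

Let $\tilde Z$ be the universal covering of $Z$, let $K=\ker\varphi$, and put $\hat Z=\tilde Z/K$. We write $\tilde H$ and $\hat H$ for the operator $H$ on these two coverings. For a compactly supported spinor $s$ on $\tilde Z$, we regard $\hat s=\sum_{k\in K}ks$ as a spinor on $\hat Z$. The next lemma is where we use that \eqref{eq:lich} holds pointwise.

\begin{lemma}\label{lem:summable}
Let $\chi$ be the characteristic function of a relatively compact Borel set in $\tilde Z$. Then the operators $\chi\tilde H^{-1}g\chi$ on $L^2(\tilde Z;S)$ are compact for all $g\in\Lambda$, and
\begin{equation}\label{eq:sum}
\sum_{g\in\Lambda}\|\chi\tilde H^{-1}g\chi\|<\infty .
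\end{equation}
For compactly supported $L^2$-spinors $s,s'$ on $\tilde Z$ we have
\begin{equation}\label{eq:periodize}
\langle\hat H^{-1}\hat s,\hat s'\rangle=\sum_{k\in K}\langle\tilde H^{-1}ks,s'\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Compactness is the Rellich lemma. By Chernoff's theorem \cite{Chernoff}, $\tilde H^2$ and $\hat H^2$ are essentially self-adjoint on compactly supported smooth spinors. Let $p_t$ be the minimal scalar heat kernel of $\tilde Z$. It is symmetric and $\Lambda$-invariant, and $\int p_t(x,y)\,dx\le1$. By \eqref{eq:lich} and semigroup domination (\cite{HSU}; for non-compact manifolds see \cite{Guneysu}),
\[
|e^{-t\tilde H^2}(x,y)|\le e^{-\kappa t}p_t(x,y).
\]
Integrating over $t$, we see that the kernel $G$ of $\tilde H^{-2}$ satisfies
\begin{equation}\label{eq:green}
|G(x,y)|\le q(x,y):=\int_0^\infty e^{-\kappa t}p_t(x,y)\,dt,\qquad \int_{\tilde Z}q(x,y)\,dx\le\frac1\kappa .
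\end{equation}

Let $F$ be the support of $\chi$, and let $\Omega$ be a relatively compact open neighborhood of $F$. Only finitely many $g$, say $\nu$ of them, satisfy $g\Omega\cap\Omega\neq\emptyset$. For every other $g$, the restriction of $G$ to $g\Omega\times\Omega$ is annihilated by $\tilde H^2$ in the first variable and by its transpose in the second. The sum of these two operators is elliptic on the product, and after translation by $(g^{-1},1)$ it does not depend on $g$. Interior elliptic estimates therefore give
\[
\|G\|_{C^1(gF\times F)}\le C_1\|G\|_{L^1(g\Omega\times\Omega)}
\]
with $C_1$ independent of $g$. The kernel of $\tilde H^{-1}$ is obtained by applying $\tilde H$ to the first variable of $G$. As $\tilde H$ commutes with $\Lambda$, we conclude that
\[
\|\chi\tilde H^{-1}g^{-1}\chi\|\le C_2\|G\|_{L^1(g\Omega\times\Omega)}
\]
for these $g$. A point lies in at most $\nu$ of the sets $g\Omega$. By \eqref{eq:green}, the right-hand sides thus sum to at most $C_2\nu\vol(\Omega)/\kappa$. This proves \eqref{eq:sum}.

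By \eqref{eq:sum}, both sides of \eqref{eq:periodize} are $L^2$-continuous for $s,s'$ supported in a fixed compact set. So we may assume that $s,s'$ are smooth. Put $\sigma=\tilde H^{-2}s$. By \eqref{eq:green}, $\sigma$ is integrable. Hence $\hat\sigma=\sum_{k\in K}k\sigma$ converges in $L^1(\hat Z;S)$, and $\hat H^2\hat\sigma=\hat s$ in the sense of distributions. Moreover, $\hat\sigma$ is bounded, since
\[
\sum_{k\in K}|\sigma(kx)|\le\int_{\tilde Z}q(x,y)\sum_{k\in K}|s(ky)|\,dy\le\frac1\kappa\sup_y\sum_{k\in K}|s(ky)| .
\]
So $\hat\sigma\in L^1\cap L^\infty\subset L^2$, and essential self-adjointness gives $\hat\sigma=\hat H^{-2}\hat s$. Pairing this identity with $\hat H\hat s'$ yields \eqref{eq:periodize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:l1}]
Choose a relatively compact Borel set $F\subset\tilde Z$ which maps bijectively onto $\supp m$. Let $\chi$ be its characteristic function and put $\cH=L^2(F;S)$. The $L^2$-spinors over the preimages of $\supp m$ in $\tilde Z$ and in $\hat Z$ are then identified with $\ell^2\Lambda\otimes\cH$ and $\ell^2\Gamma\otimes\cH$.

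Let $\tilde f$ and $\hat f$ be the projections of Lemma \ref{lem:projection} on the two coverings. They preserve these subspaces and agree with $\pi_-$ on the orthogonal complements, so we may restrict them. The coefficients of the $\Lambda$-invariant operator $\tilde f-\pi_-$ are
\[
A_g=\chi\,a\tilde H^{-1}a\,g\,\chi\in\bK(\cH),\qquad g\in\Lambda .
\]
By \eqref{eq:sum}, they define an element of the convolution algebra $I=\ell^1(\Lambda;\bK(\cH))$. The regular representation of $I+\bC\pi_++\bC\pi_-$ is faithful, so $\tilde f$ is an idempotent in this Banach algebra. We obtain a class
\[
y=[\tilde f]-[\pi_-]\in\rmK_0(I)\cong\rmK_0(\ell^1\Lambda).
\]
The isomorphism holds because $I$ is the closure of an increasing union of matrix algebras over $\ell^1\Lambda$.

By \eqref{eq:periodize}, the coefficient of $\hat f-\pi_-$ at $\gamma\in\Gamma$ is $\sum_{\varphi(g)=\gamma}A_g$. In other words, $\varphi\colon I\to C^*_r\Gamma\otimes\bK(\cH)$ carries $\tilde f-\pi_-$ to $\hat f-\pi_-$. The adjointable operators on $\cE$ are faithfully represented on $\cE\otimes_{C^*_r\Gamma}\ell^2\Gamma=L^2(\hat Z;S)$, and this representation takes the projection $f$ to $\hat f$. Thus $\varphi_*(y)=[f]-[\pi_-]$, which equals $\ind_\Gamma(Z)$ by Lemma \ref{lem:projection}. This proves Theorem \ref{theo:l1} and completes the proof of Theorem \ref{theo:main}.
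\end{proof}

\begin{remark}
Hanke and Schick \cite{HankeSchick} showed that, for all groups, the maximal index sees every class detected by cohomology of degree at most $2$. Our examples show that this cannot be extended by a natural construction. For $k\ge3$, a family of homomorphisms $\rmK_*(C^*\Gamma)\to H_k(\Gamma;\bR)$ which is natural in the finitely presented group $\Gamma$ must be zero. Indeed, by Proposition \ref{prop:OW} and Lemma \ref{lem:split}, each of its values comes from $H_k(\Lambda;\bR)=0$. Degree $3$ is also the lowest in which our construction works: a group with property (T) has finite abelianization, so $H_k(\Lambda;\bQ)\to H_k(\Gamma;\bQ)$ is onto for $k\le2$ by the five-term exact sequence.
\end{remark}

Finally, the codimension bound in the last sentence of Theorem \ref{theo:main} is optimal. This follows from the construction of $\rho_{M,N}$, by the argument used in the last proposition of \cite{KubotaSchick}.

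\begin{proposition}\label{prop:codim2}
Let $N\subset M$ be as in Theorem \ref{theo:known}, with $\alpha(N)\neq0$ in complex K-theory. Let $W\subset M$ be a compact domain with connected boundary whose interior contains $N$. Then $\alpha(W,\partial W)\ne0$.
\end{proposition}

\begin{proof}
Let $X$ be the closure of $M\setminus W$, and let $\varphi\colon\Lambda=\pi_1(X)\to\pi_1(M)=\Gamma$ be induced by the inclusion. By \cite[Section 2]{KubotaSchick}, the map $\rho_{M,N}$ factors through the map $\rho_*$ induced by a representation $\rho$ of $\Gamma$ in the Calkin algebra of a standard Hilbert module. The pullback of $\rho$ to $\pi_1(M\setminus N)$ lifts to the algebra of adjointable operators, whose K-theory vanishes. Since $\varphi$ factors through $\pi_1(M\setminus N)$, we get $\rho_{M,N}\circ\varphi_*=0$.

As $\rho_{M,N}(\alpha(M))=\alpha(N)\neq0$, the class $\alpha(M)$ is not in the image of $\varphi_*$. Hence $j(\alpha(M))\ne0$ by (1), and $\alpha(W,\partial W)\neq0$ by (2).
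\end{proof}

\end{document}
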